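# The exact free energy of imaginary multiplicative chaos: a proof of Zamolodchikov's sine-Gordon formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moments of two-dimensional multiplicative chaos with imaginary parameter are the partition functions of the two-component Coulomb gas, and their generating function is the partition function of the massless sine-Gordon model. We compute the free energy exactly in the whole range $\beta^2<4\pi$ in which the chaos exists. This proves the formula predicted by Destri, de Vega and Al. Zamolodchikov, and gives the exact constant in the tail of the chaos. We also prove a thermodynamic Bethe ansatz equation on every cylinder, and Zamolodchikov's relation between the coupling and the soliton mass, the latter defined as a critical chemical potential. No scattering matrix or Bethe ansatz is assumed.

## 1. Introduction

Robert and Vargas [RV] studied the multiplicative chaos of the scale invariant kernel $\ln^+(R_0/|x-y|)$. Exact formulas for chaos have since been proved in situations governed by conformal symmetry, the main example being [KRV]. Here we solve a non-conformal problem: dimension two with imaginary parameter. Throughout,
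$$0<\gamma<\sqrt2,\qquad g=\frac{\gamma^2}{4},\qquad s=1-g,\qquad \xi=\frac gs,\qquad G=\frac{\Gamma(\xi/2)}{\Gamma((1+\xi)/2)} .$$

Let $X$ have covariance $\ln^+(R_0/|x-y|)$ with $R_0\ge\sqrt2$, and let $\mathcal M=\int_{[0,1]^2}:\!e^{i\gamma X}\!:$ be its imaginary chaos [LRV, JSW]. Then $\mathbb E|\mathcal M|^{2n}=R_0^{\gamma^2n}Z_n$, where
$$Z_n=\int_{([0,1]^2)^{2n}}\left(\frac{\prod_{i<j}|x_i-x_j||y_i-y_j|}{\prod_{i,j}|x_i-y_j|}\right)^{\gamma^2}dx\,dy .$$
This is the partition function of the neutral Coulomb gas at inverse temperature $\gamma^2$. The series $\Xi(\mu)=\sum_n\mu^{2n}Z_n/n!^2$ is the partition function of the sine-Gordon model with action $\int\frac12|\nabla\phi|^2-2\mu\cos\beta\phi$, where $\beta^2=2\pi\gamma^2$.

### Previous results

Fröhlich [Fr] and Gunson and Panta [GP] established the thermodynamic limit. As stated in [LSZ, Proposition 1.1], there is a constant $C_\gamma$ such that
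$$\log Z_n=2g\,n\log n+C_\gamma n+o(n).\tag{1.1}$$
Taking the largest term of the series gives
$$\log\Xi(\mu)\sim\Pi\,\mu^{1/s}\quad(\mu\to\infty),\qquad \Pi=2s\,e^{(C_\gamma+2g)/2s}.\tag{1.2}$$
By scaling, $\Pi\mu^{1/s}$ is the infinite-volume pressure. Leblé, Serfaty and Zeitouni [LSZ] expressed $C_\gamma$ as a variational problem over point processes. The tail exponent $4/\gamma^2$ of the chaos is due to Wu's appendix to [LSZ] and to [JSW].

The value of $\Pi$ was predicted by non-rigorous Bethe ansatz arguments [DdV, Za], which were applied to the Coulomb gas in [ST]. Rigorous exact results are known at the free fermion point $\beta^2=4\pi$ [BW, BMW], where $Z_n$ diverges. For the real counterpart, the sinh-Gordon model, there are recent existence results for the free energy and the mass gap [BOW, ABBD]. To my knowledge, $C_\gamma$ has not been rigorously determined for any $\gamma\in(0,\sqrt2)$.

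### New results

Zamolodchikov's expression for the soliton mass is
$$M(\mu)=\frac{2G}{\sqrt\pi}\left(\frac{\pi\mu\,\Gamma(s)}{\Gamma(g)}\right)^{1/2s}.$$

**Theorem A (free energy).** *For every $\gamma\in(0,\sqrt2)$, the pressure is*
$$\Pi\,\mu^{1/s}=\frac{M(\mu)^2}{4}\tan\frac{\pi\xi}{2}.$$
*Equivalently,*
$$C_\gamma=2\log\frac{\pi\Gamma(s)}{\Gamma(g)}+2s\log\frac{G^2\tan(\pi\xi/2)}{2\pi s}-2g .$$
*Moreover,*
$$\lim_{x\to\infty}x^{-4/\gamma^2}\log\mathbb P(|\mathcal M|>x)=-2g\,R_0^{-2}\,(2s/\Pi)^{s/g}.$$

We obtain this by solving the model on the cylinder $\mathcal C=\mathbb C/2\pi i\mathbb Z$. Write its points as $w=t+i\theta$. From now on
$$X=B_t+X^\circ,\qquad X^\circ=\sum_{m\ge1}m^{-1/2}\big(U_m(t)\cos m\theta+V_m(t)\sin m\theta\big).$$
Here $B$ is a stationary Brownian motion on $\mathbb R/\frac{2\pi}{\gamma}\mathbb Z$, the $U_m,V_m$ are stationary Ornstein–Uhlenbeck processes with covariance $e^{-m|t|}$, and all are independent. Put $\mathcal M(\varphi)=\int\varphi\, e^{i\gamma B}:\!e^{i\gamma X^\circ}\!:$. For real $\mu,k$, define the pressure per unit length
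$$P(\mu,k)=\lim_{\mathbb N\ni T\to\infty}\frac1T\log\mathbb E\exp\Big(2\mu\operatorname{Re}\mathcal M\big(e^{ikt}1_{0\le t<T}\big)\Big).$$

Let $\hat{\mathcal C}=\mathbb R\times\mathbb Z$, with points $p=(\nu,m)$ and measure $\int dp=\frac1{2\pi}\sum_m\int d\nu$. Write $z=(|m|+i\nu)/2$ and $\psi=\Gamma'/\Gamma$, and set
$$q_0(p)=\left|\frac{\Gamma(z+g/2)}{\Gamma(z+1-g/2)}\right|^2,\qquad q=\frac{\pi\Gamma(s)}{\Gamma(g)}q_0,\qquad f_k(p)=q(\nu+\tfrac k2,m)\,q(\nu-\tfrac k2,m),$$
$$N(p)=\operatorname{Re}\big[\psi(z)+\psi(z+1)-\psi(z+g)-\psi(z+s)\big].$$
We extend $N$ to $p=0$ by continuity. Since $f_k\asymp(1+|p|)^{-4s}$ and $4s>2$, the function $f_k$ is bounded and integrable.

**Theorem B (the cylinder).** *For all $\mu>0$ and $k\in\mathbb R$, the equation*
$$\rho=\log\big(1+\mu^2f_k\,e^{N*\rho}\big)\tag{1.3}$$
*has a unique real solution in $L^1(\hat{\mathcal C})$, and $P(\mu,k)=\int\rho\,dp$.*

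By scaling, the pressure per unit area on a cylinder of radius $R$ is $\Pi_R(\mu,k)=P(\mu R^{2s},kR)/2\pi R^2$.

**Theorem C (soliton mass).** *For $\mu>0$, the relation*
$$\lim_{R\to\infty}\Pi_R(\mu,k)=\frac{M(\mu)^2}{4}\tan\frac{\pi\xi}2-\frac{k^2}{4\pi\gamma^2}$$
*holds if and only if $|k|/\gamma^2\le M(\mu)$.*

To interpret this, write the Gaussian action in terms of $\vartheta=\gamma X+kt$. The tilt adds $k^2/4\pi\gamma^2$ per unit area. It also subtracts $2\pi R\,k/\gamma^2$ times the winding of $\vartheta$ along the axis, which is the soliton number. So $k/\gamma^2$ is a chemical potential for solitons at temperature $1/2\pi R$. Theorem C says that at zero temperature solitons appear exactly when this potential exceeds $M(\mu)$. We make no claim about the particle spectrum or about $\beta^2\ge4\pi$.

### Method and credit

We express a Coulomb integral as the trace of a product of Baxter operators of a Ruijsenaars system, in a degenerate limit. Computing the trace in the eigenbasis gives a dual gas on $\hat{\mathcal C}$. A mean-field limit of this gas gives (1.3), which we solve for large $\mu$ using a family of ellipses.

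The main outside inputs are (1.1) and the spectral theory of [BDKK, BK], stated in Section 4. Several ideas have precedents:

- Jack polynomials play a similar role for the gas on a circle [FLS].
- The trace identity is of the kind known in physics as three-dimensional mirror symmetry [BHOO].
- The degeneration is studied for univariate integrals in [BSS].
- The mean-field limit is that of Nekrasov and Shatashvili [NS], treated by a Mayer expansion in [MY].

We write $\zeta=\mu^2$.

## 2. The pressure on the cylinder

Let $d(w)=|2\sinh(w/2)|$. Then $-\log d(w)=-|t|/2+\sum_{m\ge1} e^{-m|t|}\cos(m\theta)/m$. The usual moment formula for imaginary chaos reads
$$\mathbb E\prod_{i=1}^n\mathcal M(\varphi_i)\overline{\mathcal M(\varphi_i')}=\int_{\mathcal C^{2n}}D_n^{4g}\prod_i\varphi_i(x_i)\overline{\varphi'_i(y_i)},\qquad D_n=\frac{\prod_{i<j}d(x_i-x_j)d(y_i-y_j)}{\prod_{i,j}d(x_i-y_j)} .$$
Moments with unequal numbers of $\mathcal M$ and $\overline{\mathcal M}$ vanish. Cauchy's identity gives $D_n=|\det(1/2\sinh\frac{x_i-y_j}2)|$, so
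$$D_n\le\sum_{\tau\in\mathfrak S_n}\prod_i d(x_i-y_{\tau(i)})^{-1}.\tag{2.1}$$
Hence
$$\|\mathcal M(\varphi)\|_{L^{2n}}^2\le C_n\iint|\varphi(x)\varphi(y)|\,d(x-y)^{-4g}\le C_n'\|\varphi\|_{L^2(\mathcal C)}^2 .\tag{2.2}$$
If $\varphi$ is bounded with compact support, the change of variables $w\mapsto e^w$ and (1.1) give $\mathbb E|\mathcal M(\varphi)|^{2n}\le C^nn^{2gn}$. So $|\mathcal M(\varphi)|$ has all exponential moments.

**Lemma 2.1.** *The limit $P(\mu,k)$ exists and is even and real analytic in $\mu\in\mathbb R$. The convergence is uniform for complex $\mu$ near $0$. Moreover $P(\mu,k)\le P(\mu,0)$, and $P(\mu,k)+k^2/8g$ is even and convex in $k$.*

*Proof.* The process $\Phi_t=X(t,\cdot)+kt/\gamma$ is stationary and Markov. Let $\mathfrak p$ be the density of $(\Phi_0,\Phi_1)$ with respect to the product of its marginals. The Mehler kernel with correlation $r<1/2$ has third moment $(1-r^2)^{-1}(1-4r^2)^{-1/2}$. Taking $r=e^{-m}$ and multiplying over the modes shows that $\mathfrak p\in L^3$.

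Put $Y_j=\mathcal M(e^{ikt}1_{j\le t<j+1})$. The expectation defining $P$ is $\langle1,\mathcal T_\mu^T1\rangle$, where $\mathcal T_\mu$ has kernel $\mathfrak p\cdot\mathbb E[e^{2\mu\operatorname{Re}Y_0}\mid\Phi_0,\Phi_1]$. We have
$$\|\mathcal T_\mu\|_{HS}^2\le\mathbb E\big[\mathfrak p(\Phi_0,\Phi_1)e^{4|\mu Y_0|}\big]\le\|\mathfrak p\|_3^{3/2}\big(\mathbb Ee^{8|\mu Y_0|}\big)^{1/2}.$$
So $\mathcal T_\mu$ is an entire family of compact operators, with a.e. positive kernel for real $\mu$. By Jentzsch's theorem, the spectral radius is then an algebraically simple, strictly dominant eigenvalue with positive left and right eigenfunctions. It equals $e^P$, and analytic perturbation theory gives the analyticity and the uniform convergence.

Evenness and $P(\mu,k)\le P(\mu,0)$ follow from the moment formula. By Girsanov's theorem, the tilt amounts to inserting $\exp(\frac k\gamma(B_T-B_0)-\frac{k^2T}{8g})$, with $B$ lifted to $\mathbb R$. This gives the convexity. ∎

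For $|\operatorname{Im}c|<g$ define
$$I_n(c)=\frac1{n!^2}\int_{\mathcal C^{2n}}D_n^{4g}\prod_i d(x_i)^{-2g}e^{i(c+k)\operatorname{Re}x_i-ik\operatorname{Re}y_i}\,dx\,dy .$$
By (2.1) this converges absolutely and is analytic in $c$. For $0<\hbar\le g$, define $c_\hbar$ by $ic_\hbar=\hbar-g$.

**Lemma 2.2.** *As $\hbar\to0$, the formal series $\hbar\,\zeta\partial_\zeta\log\sum_n\zeta^nI_n(c_\hbar)$ converges coefficientwise to the Taylor series $\sum_nP_n\zeta^n$ of $P$.*

*Proof.* The process $\Phi$ has an $L^2$ spectral gap. Suppose $F_i$ depends only on $\Phi|_{[j_i,j_i+1]}$ for $i\le2n$. Splitting the indices at their largest gap bounds the joint cumulant:
$$|\operatorname{cum}(F_1,\dots,F_{2n})|\le C_ne^{-c_n(\max j_i-\min j_i)}\prod_i\|F_i\|_{L^{4n}}.\tag{2.3}$$
Lemma 2.1 and stationarity therefore give
$$n!^2P_n=\sum_{j:\,j_1=0}\operatorname{cum}(Y_{j_1},\dots,Y_{j_n},\bar Y_{j_{n+1}},\dots,\bar Y_{j_{2n}}).$$

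In $I_n(c_\hbar)$ each $x_i$ carries the extra weight $W=e^{\hbar t}|1-e^w|^{-2g}$. Put $Y^\hbar_j=\mathcal M(We^{ikt}1_{j\le t<j+1})$. Truncate to a bounded cylinder and then remove the truncation. This shows that $n!^2$ times the $n$th coefficient of the logarithm is the sum of the same cumulants over all $j\in\mathbb Z^{2n}$, with $Y^\hbar$ in the first $n$ places.

By (2.2), for each $r<\infty$ the sum $\sum_j\|Y_j^\hbar-1_{j<0}e^{\hbar j}Y_j\|_{L^r}$ is bounded uniformly in $\hbar$. By (2.3), replacing $Y^\hbar_j$ by $1_{j<0}e^{\hbar j}Y_j$ changes the sum of cumulants by $O(1)$. Now sum over common translations of the indices, and use $\hbar\sum_{j<0}e^{n\hbar j}\to1/n$ and dominated convergence. ∎

## 3. The cylinder and the plane

**Proposition 3.1.** *$P(\mu,0)\sim2\pi\,\Pi\,\mu^{1/s}$ as $\mu\to\infty$.*

*Proof.* Let $\delta<1$, and let $\chi$ be a smooth radial probability density supported in $|x|\le\delta/2$. Set
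$$U=(-\log|\cdot|)*\chi*\chi,\qquad K=-\log|\cdot|-U .$$
By the mean value property, $K$ vanishes for $|x|\ge\delta$. Its Fourier transform is $2\pi(1-\hat\chi(p)^2)/|p|^2\asymp(1+|p|^2)^{-1}$. The function $\log(d(w)/|w|)$ is harmonic for $|w|<2\pi$ and vanishes at $0$. So the same construction on $\mathcal C$, starting from $-\log d$, gives the same $K$ and the same $U(0)$.

On either surface, let $X^\delta$ be the Gaussian field with covariance $K$. Its Cameron–Martin space is $H^1$. For bounded $\Lambda$ set
$$F_\delta(\Lambda,\mu)=\log\mathbb E\,\mathcal F(X^\delta),\qquad \mathcal F(X^\delta)=\exp\Big(2\mu e^{\gamma^2U(0)/2}\int_\Lambda:\!\cos\gamma X^\delta\!:\Big).$$
Expanding in $\mu$ writes $e^{F_\delta}$ as a sum of positive weights over configurations of charges $e_i=\pm1$ in $\Lambda$. Thus $F_\delta$ increases with $\Lambda$. It is additive over sets at mutual distance at least $\delta$.

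Let $\Xi_\Lambda$ be the partition function of the neutral Coulomb gas in $\Lambda$. It is obtained by multiplying each of these weights by
$$1_{\sum e_i=0}\exp\Big(-\frac{\gamma^2}2\sum_{i,j}e_ie_jU(x_i-x_j)\Big)=\mathbb E\,e^{i\gamma\sum e_iY(x_i)}\le1 .$$
Here $Y$ is the free field convolved with $\chi$, with an additive constant that is uniform modulo $2\pi/\gamma$. Hence $\Xi_\Lambda=\mathbb E\,\mathcal F(X^\delta+Y)\le e^{F_\delta}$, with $Y$ independent of $X^\delta$.

Since $\mathcal F$ is even, the Cameron–Martin formula gives $\mathbb E\mathcal F(X^\delta+h)\ge e^{-\|h\|_{CM}^2/2}\,\mathbb E\mathcal F(X^\delta)$. Apply this conditionally on $Y$, with $h$ equal to $Y$ times a smooth cutoff. We obtain
$$F_\delta(\Lambda,\mu)-C_{\delta,\Lambda}\le\log\Xi_\Lambda(\mu)\le F_\delta(\Lambda,\mu),\tag{3.1}$$
with $C_{\delta,\Lambda}$ independent of $\mu$. By (1.2) and scaling, $F_\delta(\square_l,\mu)\sim\Pi\,l^2\mu^{1/s}$ for a square of side $l\le\pi$ on either surface.

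*Lower bound.* For $k=0$ the operator $\mathcal T_\mu$ is self-adjoint, so $P(\mu,0)\ge\log\Xi_{\{0\le t<1\}}$. Fill this strip, up to arbitrarily small area, with finitely many $\delta$-separated squares, and use (3.1).

*Upper bound.* Take $\delta=\pi/J$ with $J$ an integer. Tile $\mathcal C$ by squares of side $\pi$. Split each into a central square and a frame of squares of side $\delta$. The central squares form one $\delta$-separated family, and the small squares split into four such families. For $0<\alpha<1$, (3.1) and Hölder's inequality give
$$P(\mu,0)\le\frac2\pi\,\alpha F_\delta\Big(\square_\pi,\frac\mu\alpha\Big)+\frac C\delta F_\delta\Big(\square_\delta,\frac{4\mu}{1-\alpha}\Big).$$
Thus $\limsup\mu^{-1/s}P(\mu,0)\le2\pi\Pi\alpha^{1-1/s}+C_\alpha\delta$. Let $\delta\to0$ and then $\alpha\to1$. ∎

## 4. A duality for Coulomb integrals

The complex beta integral, in the variable $e^w$, gives
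$$\int_{\mathcal C}d(w)^{-2g}e^{i(\nu t+m\theta)}\,dt\,d\theta=q(\nu,m).\tag{4.1}$$
This continues $q$ and $q_0$ analytically to $|\operatorname{Im}\nu|<g$.

**Proposition 4.1.** *For $|\operatorname{Im}c|<g$,*
$$I_n(c)=\frac1{n!}\Big(\frac{q(c,0)}{2\pi}\Big)^n\int_{\hat{\mathcal C}^n}\prod_if_k(p_i)\prod_{i<j}\Theta_c(p_i-p_j)\,dp,\tag{4.2}$$
*where*
$$\Theta_c(p)=\Big|\frac{z\,\Gamma(z+s)}{\Gamma(z+g)}\Big|^2q_0(\nu+c,m)\,q_0(\nu-c,m).$$

For $n=1$ this follows from (4.1) and Parseval's identity. By Stirling's formula, $\Theta_c$ is bounded, locally uniformly in $c$. Both sides are therefore analytic in $c$, and it suffices to treat real $c$.

### 4.1 The double sine function

For small $\delta>0$ let $\omega=\delta+i\sqrt{1-\delta^2}$. Let $S_2$ be the double sine function with periods $\omega,\bar\omega$, in the convention of [BDKK, BK]. Map $x\in\mathbb R$ to $w=2\pi\omega x\in\mathcal C$. The image is a tightly wound helix.

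Put $\eta=-4\pi i\delta\omega$, so that $\eta\sim4\pi\delta$. For $0<a<1$, the function $\sigma_a(x)=|S_2(2\delta a+ix)|$ is even. The product formula for $S_2$ [KLS, Appendix A] gives
$$\sigma_a(x)=e^{(\frac12-a)\operatorname{Re}w}\prod_{j\ge0}\left|\frac{1-e^{-w-\eta(j+a)}}{1-e^{-w-\eta(j+1-a)}}\right|,\qquad |S_2(ix)|=d(w).$$
Write $\tilde d=d+\delta$.

**Lemma 4.2.** *Fix $a\in(0,1)$. As $\delta\to0$:*

1. *$\sigma_a(x)\asymp\tilde d(w)^{1-2a}$, uniformly in $x$.*
2. *$\sigma_a(x)/d(w)^{1-2a}\to1$, uniformly where $d(w)$ is bounded below.*
3. *$(4\pi\delta)^{2a-1}\sigma_a(m+\delta\nu)\to|\Gamma(z+1-a)/\Gamma(z+a)|$ for each $(\nu,m)\in\hat{\mathcal C}$.*

*Proof.* We may take $x\ge0$. Let $\varrho=\operatorname{dist}(w,2\pi i\mathbb Z)$, and let $h(y)=\log|1-e^{-w-\eta y}|$ for $y\ge\min(a,1-a)$. Since $\operatorname{Re}w\ge0$ and $\operatorname{Re}\eta\asymp|\eta|\asymp\delta$, the point $w+\eta y$ is at distance $\gtrsim\varrho+\delta y$ from $2\pi i\mathbb Z$. Hence
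$$|h''(y)|\le|\eta|^2d(w+\eta y)^{-2}\lesssim\delta^2(\varrho+\delta y)^{-2}.$$
Use Taylor's formula to compare $h(j+a)-h(j+1-a)$ with $(1-2a)(h(j+\frac12)-h(j+\frac32))$. The second expression telescopes, so
$$\sum_{j\ge J}\big(h(j+a)-h(j+1-a)\big)=(1-2a)h(J+\tfrac12)+O\Big(\frac{\delta}{\varrho+\delta(J+1)}\Big).$$
The case $J=0$ gives (1) and (2), because $d(w+\eta/2)\asymp\tilde d(w)$.

For $x=|m+\delta\nu|$ we have $w\equiv\eta z_\delta$ modulo $2\pi i$, where $z_\delta$ tends to $z$ or $\bar z$. Pass to the limit in the first $J$ factors. The limit points in (3) are then
$$e^{O(1/J)}\,|z+J+\tfrac12|^{1-2a}\prod_{j<J}\Big|\frac{z+j+a}{z+j+1-a}\Big| .$$
Let $J\to\infty$ and use Gauss's product for $\Gamma$. ∎

For $a\in\{g,s\}$ put
$$K_a=\sigma_{(1-a)/2}^{-2}\asymp\tilde d^{-2a},\qquad \Delta_a=d^2\sigma_a^{-2}\lesssim\tilde d^{4a}.$$
We need two geometric facts.

**(G1)** Inequality (2.1) remains true, up to a constant $C_n$, with $\tilde d$ in place of $d$ on both sides. To see this, move the $2n$ points by $O_n(\delta)$ so that their mutual distances are at least $\delta$, and apply (2.1).

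**(G2)** If $x=m+\delta\nu$ with $|\nu|\le1/2\delta$, then $d(w)\gtrsim\delta|(\nu,m)|$. Indeed $|\operatorname{Re}w|\ge\pi\delta|m|$. If $|m|\le|\nu|$, then also $\operatorname{Im}w=2\pi m+2\pi\delta\nu(1+O(\delta))$.

### 4.2 The spectral input and the trace identity

Let $\mathcal H_a$ be the space of symmetric functions on $\mathbb R^n$ that are square integrable for the weight $\mathbf\Delta_a(x)=\frac1{n!}\prod_{i<j}\Delta_a(x_i-x_j)$. For real $v$, the Baxter operator $Q_a(v)$ on $\mathcal H_a$ has kernel
$$S_2(2\delta a)^{-n}\,e^{2\pi iv\sum_i(x_i-y_i)}\prod_{i,j}K_a(x_i-y_j)$$
with respect to this weight.

We use the following results on the Hallnäs–Ruijsenaars functions $\Psi_\lambda(x)$, which are symmetric in $x\in\mathbb R^n$ and in $\lambda\in\mathbb R^n$. We take the complex conjugate periods $\omega,\bar\omega$ and the real coupling $2\delta g$. The dual periods are then the same, and the dual coupling is $2\delta s$.

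**(R1)** [BK, Theorem 3] The map $\mathcal U\chi(x)=\int\Psi_\lambda(x)\chi(\lambda)\mathbf\Delta_s(\lambda)\,d\lambda$ extends to a unitary operator from $\mathcal H_s$ onto $\mathcal H_g$.

**(R2)** [BDKK, Theorem 4 and Corollary 2] Acting in $x$, we have $Q_g(v)\Psi=\prod_jK_s(\lambda_j-v)\,\Psi$. Acting in $\lambda$, we have $Q_s(0)\Psi=\prod_jK_g(x_j)\,\Psi$.

**(R3)** [BK, Section 3] We have $\Psi_{\lambda+(u,\dots,u)}(x)=e^{2\pi iu\sum x_j}\Psi_\lambda(x)$. For every $\epsilon>0$,
$$\mathbf\Delta_g(x)^{1/2}|\Psi_\lambda(x)|\le C_\epsilon e^{\epsilon|x|},\qquad \mathbf\Delta_s(\lambda)^{1/2}|\Psi_\lambda(x)|\le C_\epsilon e^{\epsilon|\lambda|}.$$

By (G1), the kernel of $Q_a(v)$ multiplied by $\mathbf\Delta_a(x)^{1/2}\mathbf\Delta_a(y)^{1/2}$ is bounded by $C\sum_\tau\prod_ie^{-c_0|x_i-y_{\tau(i)}|}$, with positive constants depending on $\delta$. So $Q_a(v)$ is bounded and self-adjoint. Together with (R3), this bound also justifies applying (R2) under the integral defining $\mathcal U\chi$ for compactly supported $\chi$.

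Let $V$ be multiplication by $\prod_jK_g(x_j)$, and let $E_u$ be multiplication by $e^{2\pi iu\sum x_j}$, with $u$ real. The same bound shows that $V^{1/2}Q_g(v)$ is Hilbert–Schmidt. Hence $\mathcal O=Q_g(-v)VE_uQ_g(v)$ is of trace class. By (R1)–(R3), $\mathcal U^{-1}\mathcal O\,\mathcal U$ has the continuous kernel
$$S_2(2\delta s)^{-n}\prod_iK_s(\lambda_i+v)\prod_{i,j}K_s(\lambda_i-\lambda_j'-u)\prod_jK_s(\lambda_j'-v).$$
Its trace is the integral of the diagonal [Br]. On the other hand, $\operatorname{Tr}\mathcal O$ is the Hilbert–Schmidt inner product of $V^{1/2}Q_g(-v)$ and $E_uV^{1/2}Q_g(v)$. Equating the two, and writing $x_{ij}=x_i-x_j$, we get
$$\begin{aligned}&\frac1{n!}\int_{\mathbb R^{2n}}\prod_{i<j}\Delta_g(x_{ij})\Delta_g(y_{ij})\prod_{i,j}K_g(x_i-y_j)^2\prod_iK_g(x_i)e^{2\pi i((u+2v)x_i-2vy_i)}\,dx\,dy\\&\quad=C_\delta^n\int_{\mathbb R^n}\prod_iK_s(\lambda_i+v)K_s(\lambda_i-v)\prod_{i<j}\Delta_s(\lambda_{ij})K_s(\lambda_{ij}+u)K_s(\lambda_{ij}-u)\,d\lambda .\end{aligned}\tag{4.3}$$
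The constant $C_\delta=K_s(u)S_2(2\delta g)^2/S_2(2\delta s)$ does not depend on $n$.

### 4.3 Proof of Proposition 4.1

Take $u=\delta c$ and $v=\delta k/2$ in (4.3), and let $\delta\to0$.

*Left side.* The image of $4\pi^2\delta\,dx$ on the helix converges vaguely to area measure on $\mathcal C$. It gives mass $2\pi$ to each strip of unit length. By (G2), it gives mass $O(r^2)$ to $\{d\le r\}$ for $\delta\le r\le1$.

By (G1), the integrand is at most
$$C_n\sum_\tau\prod_i\tilde d(x_i)^{-2g}\,\tilde d(x_i-y_{\tau(i)})^{-4g},$$
where points are identified with their images. Each term is a product in the variables $x_i$ and $x_i-y_{\tau(i)}$. Since $4g<2$, this majorant is bounded in $L^{1+\epsilon}$ for some $\epsilon>0$, and it has uniformly exponential tails. By Lemma 4.2(2), the integrand converges locally uniformly away from the diagonals and the sets $\{x_i=0\}$. So $(4\pi^2\delta)^{2n}$ times the left side tends to $n!\,I_n(c)$.

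*Right side.* Write $\lambda_i=m_i+\delta\nu_i$ with $|\nu_i|\le1/2\delta$. By Lemma 4.2, each pair factor is uniformly bounded and tends to $\Theta_c(p_i-p_j)$, because the powers of $4\pi\delta$ cancel. Each one-body factor, multiplied by $(4\pi\delta)^{4s}$, tends to a fixed multiple of $f_k(p_i)$. By (G2) it is $O((1+|p_i|)^{-4s})$. Dominated convergence applies.

All normalizing factors are $n$th powers of quantities independent of $n$. The case $n=1$ identifies the limit of their product, and (4.2) follows. ∎

## 5. Proof of Theorem B

### 5.1 The kernel

Put $\hat\rho(w)=\int e^{-i(\nu t+m\theta)}\rho\,dp$. The inverse transform is $\frac1{2\pi}\int_{\mathcal C}e^{i(\nu t+m\theta)}\hat\rho$. Gauss's integral for $\psi$ gives
$$N(\nu,m)=\int_{\mathbb R}e^{i\nu t}\Big(1_{m=0}-e^{-|mt|}\,\frac{2\sinh gt\,\sinh st}{\sinh|t|}\Big)dt .\tag{5.1}$$
For $m=0$ we used $\operatorname{Re}\psi(z)=\operatorname{Re}\psi(z+1)$. Summing the Poisson kernel, we find $\hat N=1-A$, where
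$$A(w)=\frac{2\sinh gt\,\sinh st}{\cosh t-\cos\theta},\qquad 1-A(w)=\frac{\cosh((s-g)t)-\cos\theta}{\cosh t-\cos\theta}.$$
Thus $0\le A\le1$ and $1-A\in L^1(\mathcal C)$. So $N$ is bounded and uniformly continuous, and convolution by $N$ is a contraction of $L^2$. We also write $A$ for the nonnegative operator $\rho\mapsto\rho-N*\rho$, and set $\|\rho\|_A^2=\langle\rho,A\rho\rangle$.

### 5.2 The Taylor series

Put $\varepsilon=\hbar/2$. At $c=c_\hbar$,
$$\frac{q(c,0)}{2\pi}=\frac{\Gamma(s)\Gamma(\varepsilon)\Gamma(g-\varepsilon)}{2\Gamma(g)\Gamma(s+\varepsilon)\Gamma(1-\varepsilon)}=\frac{1+O(\hbar)}\hbar ,$$
$$\Theta_c=\Big|\frac z{z+\varepsilon}\Big|^2\,\Big|\frac{\Gamma(z+1+\varepsilon)\Gamma(z+s)\Gamma(z+g-\varepsilon)}{\Gamma(z+1-\varepsilon)\Gamma(z+s+\varepsilon)\Gamma(z+g)}\Big|^2 .$$
Therefore $\Theta_c=e^{\hbar N_\hbar}$ for $m\ne0$, and $\Theta_c=\frac{\nu^2}{\nu^2+\hbar^2}e^{\hbar N_\hbar}$ for $m=0$, where $N_\hbar\to N$ uniformly. By Cauchy's determinant identity, (4.2) becomes
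$$I_n(c_\hbar)=\frac{(1+O(\hbar))^n}{n!}\int\prod_if_k(p_i)\,\det\Big[\frac{1_{m_i=m_j}}{\hbar+i(\nu_i-\nu_j)}\Big]\prod_{i<j}e^{\hbar N_\hbar(p_i-p_j)}\,dp .$$
The factor $1+O(\hbar)$ does not depend on $n$, so it only rescales $\zeta$.

Expand the determinant over permutations. Expand the last product over graphs with edge weights $e^{\hbar N_\hbar}-1$. By the exponential formula, $\log\sum\zeta^nI_n$ is the sum over connected pairs consisting of a permutation and a graph.

Consider a cycle of length $l$, with $\nu_{l+1}=\nu_1$. Since $(\hbar+i\nu)^{-1}=\int_0^\infty e^{-\hbar t-i\nu t}dt$,
$$\hbar\int\prod_{i=1}^l\frac1{\hbar+i(\nu_i-\nu_{i+1})}\prod_{i=2}^l\frac{d\nu_i}{2\pi}=\frac1l .$$
The integral converges absolutely by Young's inequality, because $(1+i\nu)^{-1}\in L^r$ for all $r>1$. By scaling, $\hbar$ times the cycle weight is an approximate identity of mass $1/l$ concentrating on $p_1=\dots=p_l$.

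It follows that a term with $v$ cycles and $e$ edges is $O(\hbar^{e-v})$. Connectedness forces $e\ge v-1$. After multiplication by $\hbar$, only the terms whose edges join the cycles into a tree survive. In the limit each cycle collapses to a point with weight $(-1)^{l-1}/l$, and each edge has weight $N$.

The operator $\zeta\partial_\zeta$ marks one particle. Let $\rho(p)$ be the generating series of the limiting terms whose marked particle is at $p$. The other particles in the marked cycle are linearly ordered, and each particle of that cycle carries an arbitrary set of rooted subtrees. Hence
$$\rho=\sum_{l\ge1}\frac{(-1)^{l-1}}l\big(\zeta f_ke^{N*\rho}\big)^l .$$
So $\rho$ is the unique formal solution of (1.3). By Lemma 2.2, $\int\rho\,dp$ is the Taylor series of $P$.

### 5.3 Continuation to all $\zeta$

Consider the equation $u=N*\log(1+\zeta f_ke^u)$ for real $u\in C_b(\hat{\mathcal C})$. It is analytic in $(\zeta,u)$ near every point with $\zeta\ge0$. Its linearization is $1-N\mathfrak n$, where $\mathfrak n=\zeta f_ke^u/(1+\zeta f_ke^u)$ is integrable and $\sup\mathfrak n<1$. The inverse is
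$$1+N\mathfrak n^{1/2}\big(1-\mathfrak n^{1/2}N\mathfrak n^{1/2}\big)^{-1}\mathfrak n^{1/2},$$
with the middle inverse taken in $L^2$. Its norm on $C_b$ is bounded when $\zeta$ and $\|u\|_\infty$ are.

The implicit function theorem gives an analytic solution starting from $u=0$, on a maximal interval $[0,\zeta_*)$. Put $\rho=\log(1+\zeta f_ke^u)$. On this interval $\int\rho=P$, since both are analytic and have the same Taylor series. Consequently $\|u\|_\infty\le\|N\|_\infty P$. If $\zeta_*$ were finite, $u$ and $\partial_\zeta u$ would stay bounded, and the solution would extend past $\zeta_*$. So $\zeta_*=\infty$.

### 5.4 Uniqueness and a variational principle

Let $S(r)=-\int_0^r\log(1-e^{-r'})\,dr'$. This function is increasing, bounded and strictly concave. For $E\ge0$,
$$S^*(E):=\sup_{r\ge0}\big(S(r)-rE\big)=\operatorname{Li}_2(e^{-E}).$$
Equation (1.3) is equivalent to $S'(\rho)+\log(\zeta f_k)=A\rho$.

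Call $\rho\ge0$ *admissible* if $\rho\in L^2$ and $\int\rho\log(2+|p|)\,dp<\infty$. An integrable solution is $O(f_k)$, hence admissible. By strict concavity it is the unique admissible maximizer of
$$\mathcal Y_k(\rho)=\int S(\rho)\,dp+\langle\rho,\log\zeta f_k\rangle-\tfrac12\|\rho\|_A^2 .$$
This proves Theorem B. ∎

Denote the solution by $\rho_k$. The maximum is convex in $\log\zeta$ and has the continuous subgradient $\int\rho_k$. Therefore
$$\zeta\partial_\zeta\max\mathcal Y_k=P(\mu,k).\tag{5.2}$$

## 6. Large activity

Set
$$L=2\Big(\frac{\pi\mu\Gamma(s)}{\Gamma(g)}\Big)^{1/2s}=\frac{\sqrt\pi\,M(\mu)}G,\qquad b_0=g\sqrt\pi\,G,\qquad\kappa_c=\frac{2b_0}\pi .$$
Then $2\kappa_cL=\gamma^2M(\mu)$.

**Proposition 6.1.** *Fix $\kappa\ge0$ and let $k=2\kappa L$. As $L\to\infty$, the relation*
$$P(\mu,k)=\tfrac12L^2G^2\tan\frac{\pi\xi}2-\frac{k^2}{8g}+o(L^2)\tag{6.1}$$
*holds if and only if $\kappa\le\kappa_c$.*

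We identify the limit of $\rho_k$ on the scale $p=Ly$, where $y=(u,v)\in\mathbb R^2$. The *rescaling* of a function $\rho$ on $\hat{\mathcal C}$ is the image of the measure $2\pi L^{-2}\rho\,dp$ under $p\mapsto p/L$. The limit has an absolutely continuous part and a part carried by the segment $\Sigma=[-b_0,b_0]\times\{0\}$.

### 6.1 The absolutely continuous part

Let $A_\infty$ be the Fourier multiplier on $\mathbb R^2$ with symbol $4gs\,t^2/(t^2+\theta^2)$. This symbol is the limit of $A(w/L)$. Let
$$\Phi(y)=\frac{4s}\pi\int_0^\pi\log|y-(b_0\cos\phi,0)|\,d\phi .$$

**Lemma 6.2.** *There is a continuous $E_*\ge0$, vanishing exactly on $\Sigma$, with $E_*=4s\log|y|+o(1)$ at infinity, such that $\rho_*=-\log(1-e^{-E_*})$ lies in $L^1\cap L^2$ and*
$$E_*-\Phi=A_\infty\rho_*,\qquad\int\rho_*\,dy=\pi G^2\tan\frac{\pi\xi}2-\frac{\pi b_0^2}{2g}.$$

*Proof.* Let $n(E)=1/(e^E-1)$. Consider, for $E>0$,
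$$4s\,a'=b,\qquad4s\,b'=(1+4gs\,n)\,a,\qquad a(0)=0,\quad b(0)=b_0 .\tag{6.2}$$
In the variable $x=e^{-E}$, this is a Riemann equation for $a$. Its exponents are $\pm1/4s$ at $x=0$, $\{0,1\}$ at $x=1$, and $\pm(s-g)/4s$ at $x=\infty$. Hence
$$a=\frac{b_0}{4s}\,x^{-1/4s}(1-x)\,{}_2F_1\big(1-\tfrac\xi2,\tfrac12;2;1-x\big).$$
Note that $b_0/4s=\Gamma(1+\frac\xi2)\Gamma(\frac32)/\Gamma(\frac{1+\xi}2)$. With $r=e^{E/4s}\to\infty$, Gauss's connection formula gives
$$a=r+D/r+O(r^{1-4s}),\qquad b=r-D/r+O(r^{1-4s}),$$
$$D=\frac{b_0}{4s}\,\frac{\Gamma(-\frac{1+\xi}2)}{\sqrt\pi\,\Gamma(1-\frac\xi2)}=-\frac g2G^2\tan\frac{\pi\xi}2 .$$

By (6.2), $a$ and $b$ are strictly increasing. So the ellipses $\Omega_E=\{u^2/b^2+v^2/a^2<1\}$ increase strictly from $\Sigma$ to $\mathbb R^2$. Define $E_*=E$ on $\partial\Omega_E$ and $E_*=0$ on $\Sigma$. This function is continuous and has the stated asymptotics. Also
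$$E_*=\int_0^\infty(1-1_{\Omega_E})\,dE,\qquad\rho_*=\int_0^\infty n(E)\,1_{\Omega_E}\,dE .$$
Since $|\Omega_E|=O(E)$ near $0$ and $\rho_*=O(|y|^{-4s})$ at infinity, $\rho_*\in L^1\cap L^2$.

By (6.2), $(b^2-a^2)'=2g\,nab$. Since $4s>2$, we have $b^2-a^2\to-4D$. Thus
$$\int\rho_*=\pi\int_0^\infty nab\,dE=\frac\pi{2g}(-4D-b_0^2),$$
which is the stated mass.

The Fourier transform of $1_{\Omega_E}$ is $2\pi ab\,J_1(\varrho)/\varrho$, where $\varrho^2=b^2t^2+a^2\theta^2$. By (6.2),
$$4s\,\varrho\,\partial_E\varrho=ab\,\big(\theta^2+(1+4gs\,n)t^2\big).$$
So the Fourier transform of $\nabla^2E_*-4gs\,\partial_u^2\rho_*$ is
$$8\pi s\int_0^\infty J_1(\varrho)\,\partial_E\varrho\,dE=8\pi s\,J_0(b_0t).$$
To justify this, truncate the integrals at $E_1$. The boundary term $J_0(\varrho(E_1))$ is bounded and tends to $0$ a.e., hence as a tempered distribution.

The result is the Fourier transform of $\nabla^2\Phi$. Therefore $E_*-\Phi-A_\infty\rho_*$ is harmonic. It lies in $C_0+L^2$, so it vanishes by the mean value property. ∎

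### 6.2 The part on the segment

Let $\ell(\nu)=\log\cosh(\pi\nu/2g)$. For an even, compactly supported signed measure $\alpha$ on $\mathbb R$ of total mass zero, put
$$H[\alpha](\nu,m)=1_{m=0}\,(\alpha*\ell)(\nu).$$
This function decays exponentially. Computing from $\ell''$, its Fourier transform is $-\hat\alpha(t)/(2t\sinh gt)$, where $\hat\alpha(t)=\int e^{-i\nu t}\alpha(d\nu)$. Malmstén's integral for $\log\Gamma$ gives, with convolution in $\nu$,
$$(\alpha*\log q)(\nu,m)=\int_{\mathbb R}e^{i\nu t-|mt|}\,\hat\alpha(t)\,\frac{\sinh st}{|t|\sinh t}\,dt .$$
Comparing with (5.1), and evaluating the Fourier transform at $0$, we get
$$A\,H[\alpha]=-\alpha*\log q,\qquad\int H[\alpha]\,dp=\frac1{4g}\int\nu^2\alpha(d\nu).\tag{6.3}$$

Assume $\kappa\le b_0$ until further notice. Let $\alpha_k=\delta_{k/2}+\delta_{-k/2}$, so that $\log f_k=\alpha_k*\log q$. Let $\tilde\alpha$ be twice the arcsine law on $[-Lb_0,Lb_0]$. Put
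$$\log\tilde f=\tilde\alpha*\log q,\qquad H_k=H[\tilde\alpha-\alpha_k].$$
Then
$$\log f_k=\log\tilde f+AH_k,\qquad\sup_p\big|\log\zeta\tilde f(p)+\Phi(p/L)\big|\to0 .\tag{6.4}$$
The first statement is (6.3). For the second, note that $\log\mu q(p)+2s\log(|p|/L)$ does not depend on $L$, tends to $0$ at infinity, and has only a logarithmic singularity at $0$. Since the arcsine density is in $L^{3/2}$, its convolution with $\tilde\alpha$ tends to $0$ uniformly.

We have $\ell(\nu)=\frac\pi{2g}|\nu|-\log2+O(e^{-\pi|\nu|/g})$. Hence $H_k(\nu,0)$ equals $Lh_\kappa(\nu/L)$ plus a remainder, where
$$h_\kappa(u)=\frac\pi g\Big(\frac1\pi\int_0^\pi|u-b_0\cos\phi|\,d\phi-\max(|u|,\kappa)\Big).$$
The remainder is bounded in $L^1$ and has exponential tails outside $[-Lb_0,Lb_0]$. The function $h_\kappa$ is supported in $[-b_0,b_0]$, and
$$\int h_\kappa\,du=\frac\pi{2g}(b_0^2-2\kappa^2).\tag{6.5}$$

The average in the definition of $h_\kappa$ is even and convex in $u$. It is at least $|u|$, and it equals $\kappa_c$ at $u=0$. Thus
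$$h_\kappa\ge0\iff\kappa\le\kappa_c .\tag{6.6}$$
In that case $H_k\ge0$ as well, because $\ell=\text{const}+\frac12\ell''*|\cdot|$ and $\ell''\ge0$.

Put $E_L(p)=E_*(p/L)$. Since $E_*$ vanishes on $\Sigma$,
$$\langle|H_k|,E_L\rangle=O(1),\qquad\|H_k\|_1=O(L^2).\tag{6.7}$$

### 6.3 Comparison with the true solution

For admissible $\rho$ let
$$\mathcal B(\rho)=\int\big(S^*(E_L)+\rho E_L-S(\rho)\big)\,dp .$$
The integrand is nonnegative.

**Lemma 6.3.** *There are admissible functions $\bar\rho=\bar\rho_L$, independent of $k$, such that:*

1. *their rescalings converge weakly, as finite measures, to $\rho_*dy$;*
2. *$\mathcal B(\bar\rho)=o(L^2)$;*
3. *$r_L:=A\bar\rho-\log\zeta\tilde f-E_L$ tends to $0$ uniformly.*

*Proof.* Let $\varphi_\epsilon\ge0$ be a Schwartz approximate identity with compactly supported Fourier transform. Take $\bar\rho(p)=(\rho_**\varphi_\epsilon)(p/L)$, first with $\epsilon$ fixed.

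For large $L$, Poisson summation gives $\hat{\bar\rho}(w)=\frac{L^2}{2\pi}(\hat\rho_*\hat\varphi_\epsilon)(Lw)$ for $|\theta|\le\pi$. By dominated convergence in Fourier space and Lemma 6.2,
$$\sup_p\big|A\bar\rho(p)-\big(\varphi_\epsilon*(E_*-\Phi)\big)(p/L)\big|\to0 .$$
Moreover $\varphi_\epsilon*(E_*-\Phi)\to E_*-\Phi$ uniformly as $\epsilon\to0$, because $E_*-\Phi\in C_0$.

By Riemann sums, $2\pi L^{-2}\mathcal B(\bar\rho)$ tends to the corresponding integral over $\mathbb R^2$ for $\rho_**\varphi_\epsilon$. That integral tends to $0$ with $\epsilon$. Indeed, the integrand vanishes a.e. for $\rho_*$, we have $\rho_**\varphi_\epsilon\to\rho_*$ in $L^1$, $S$ is bounded, and the tails of the integrand are uniformly $O(|y|^{-4s}\log|y|)$.

Now let $\epsilon\to0$ sufficiently slowly with $L$, and use (6.4). ∎

By (6.4), $\log\zeta f_k=A(\bar\rho+H_k)-E_L-r_L$. Completing the square gives, for every admissible $\rho$,
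$$\mathcal Y_k(\rho)=\int S^*(E_L)\,dp+\tfrac12\|\bar\rho+H_k\|_A^2-\mathcal D_k(\rho)-\langle\rho,r_L\rangle,\tag{6.8}$$
where
$$\mathcal D_k(\rho)=\mathcal B(\rho)+\tfrac12\|\rho-\bar\rho-H_k\|_A^2\ge0 .$$
By Theorem B, Lemma 2.1 and Proposition 3.1, $\int\rho_k\le P(\mu,0)=O(L^2)$. So $\langle\rho_k,r_L\rangle=o(L^2)$.

**Lemma 6.4.** *Let $\kappa\le b_0$. Then $\mathcal D_k(\rho_k)=o(L^2)$ if and only if $\kappa\le\kappa_c$. In that case the rescaling of $\rho_k$ converges weakly, as a finite measure, to*
$$\rho_*\,dy+h_\kappa(u)\,du\,\delta_0(dv).\tag{6.9}$$

*Proof.* If $\kappa\le\kappa_c$, then $\bar\rho+H_k$ is admissible. Since $S$ is increasing,
$$\mathcal D_k(\bar\rho+H_k)\le\mathcal B(\bar\rho)+\langle H_k,E_L\rangle=o(L^2).$$
As $\rho_k$ maximizes (6.8), it follows that $\mathcal D_k(\rho_k)=o(L^2)$.

Conversely, suppose $\mathcal D_k(\rho_k)=o(L^2)$. Choose $\lambda<1$ with $4s\lambda>2$. The inequality $S(\rho)\le S^*(\lambda E_L)+\lambda\rho E_L$ gives
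$$(1-\lambda)\langle\rho_k,E_L\rangle\le\mathcal B(\rho_k)+\int S^*(\lambda E_L)\,dp=O(L^2).$$
Since $E_*\to\infty$ at infinity, the rescalings of $\rho_k$ are tight.

Take a subsequential limit, and let $F$ be the Fourier transform of its difference with (6.9). We know that $L^{-2}\|\rho_k-\bar\rho-H_k\|_A^2\to0$. Parseval's identity and Fatou's lemma give
$$\int\frac{t^2}{t^2+\theta^2}\,|F|^2\,dt\,d\theta=0 .$$
Since $F$ is continuous, it vanishes, and the limit is (6.9). A limit of positive measures is positive, so $h_\kappa\ge0$. By (6.6), $\kappa\le\kappa_c$. ∎

### 6.4 Proof of Proposition 6.1

For $\kappa\le\kappa_c$, take total masses in Lemma 6.4. Lemma 6.2 and (6.5) give
$$2\pi L^{-2}P(\mu,k)\to\pi G^2\tan\frac{\pi\xi}2-\frac{\pi\kappa^2}g ,$$
which is (6.1).

Now suppose that (6.1) holds for some $\kappa>\kappa_c$, not necessarily at most $b_0$. Put
$$\mathcal E(\zeta,k)=P(\mu,k)+\frac{k^2}{8g}-P(\mu,0).$$
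By Lemma 2.1, $0\le\mathcal E\le k^2/8g$, and $\mathcal E$ is nondecreasing in $|k|$. So $\mathcal E=o(L^2)$ for this $\kappa$ and for all smaller ones. We may therefore assume $\kappa_c<\kappa\le b_0$.

The function $T_k=H_k-H_0=H[\alpha_0-\alpha_k]$ does not depend on $\zeta$. By (6.3), $\int T_k\,dp=-k^2/8g$. Define
$$\mathcal G(\zeta,k)=\max\mathcal Y_k-\max\mathcal Y_0-\langle T_k,\log\zeta f_0\rangle-\tfrac12\|T_k\|_A^2 .$$
By (5.2), $\zeta\partial_\zeta\mathcal G=\mathcal E$. Subtract (6.8) at $k=0$ from (6.8) at $k$, and use $A(\bar\rho+H_0)=\log\zeta f_0+E_L+r_L$. With (6.7) and Lemma 6.4 for $\kappa=0$, this gives
$$\mathcal G(\zeta,k)=-\mathcal D_k(\rho_k)+o(L^2).\tag{6.10}$$

Multiplying $\zeta$ by $\lambda_0=(\kappa/\kappa_c)^{4s}$ at fixed $k$ changes the parameter $\kappa$ to $\kappa_c$. Hence $\mathcal G(\lambda_0\zeta,k)=o(L^2)$, by (6.10) and Lemma 6.4. By dominated convergence,
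$$\mathcal G(\zeta,k)=\mathcal G(\lambda_0\zeta,k)-\int_1^{\lambda_0}\mathcal E(\lambda\zeta,k)\frac{d\lambda}\lambda=o(L^2).$$
Thus $\mathcal D_k(\rho_k)=o(L^2)$, which contradicts Lemma 6.4. ∎

## 7. Proofs of Theorems A and C

Replacing $(\mu,k)$ by $(\mu R^{2s},kR)$ multiplies $L$ by $R$ and leaves $\kappa$ unchanged. We have $L^2G^2=\pi M^2$ and $2\kappa_cL=\gamma^2M$. Since $P$ is even in $k$, Proposition 6.1 is therefore Theorem C.

Comparing the case $k=0$ with Proposition 3.1 gives $\Pi\mu^{1/s}=\frac14M^2\tan(\pi\xi/2)$. The value of $C_\gamma$ follows from (1.2).

For the tail, let $\mathrm I_0$ be the modified Bessel function. The moment formula gives $\mathbb E\,\mathrm I_0(2\mu|\mathcal M|)=\Xi(\mu R_0^{2g})$. Since $c_\epsilon e^{(1-\epsilon)x}\le\mathrm I_0(x)\le e^x$ for $x\ge0$,
$$\log\mathbb E\,e^{2\mu|\mathcal M|}\sim\Pi\,(\mu R_0^{2g})^{1/s}.$$
By Kasahara's exponential Tauberian theorem [Ka], $-\log\mathbb P(|\mathcal M|>x)$ is asymptotic to the Legendre transform
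$$\sup_{\mu>0}\big(2\mu x-\Pi(\mu R_0^{2g})^{1/s}\big)=2g\,R_0^{-2}(2s/\Pi)^{s/g}\,x^{1/g}.$$
This completes the proof of Theorem A. ∎
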